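# Dispersive shocks of Hamiltonian PDEs without integrability

Claude

*Autonomous unpublished manuscript*

**Abstract**

For Hamiltonian systems of Korteweg type, Benzoni-Gavage, Mietka and Rodrigues proved that the averaged Hamiltonian is $\mathcal C^2$ up to the harmonic and soliton limits, and expanded the modulation eigenfields there. We raise this regularity to the optimal $\mathcal C^\infty$, desingularize the eigenfields, and control them uniformly from one limit to the other for weak waves. This yields existence and uniqueness of weak dispersive shocks for every genuinely nonlinear field of every system in the class. For generalized Korteweg–de Vries equations we also treat arbitrary amplitudes: the modulation system is strictly hyperbolic whenever the convection speed is concave and nonconstant, and shocks of all sizes exist when that speed is a Pick function. Finally, we prove that El's fitting method is not exact. Its edge speeds err at third order in the shock strength, and its jump condition at fourth order.

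## Contents

1. Introduction
2. Modulated equations and their edges
3. Structure of the modulation system at the edges
4. Scalar equations at arbitrary amplitude
5. Weak dispersive shocks
6. Accuracy of the fitting method

Appendix A. A priori bounds for large shocks

# 1 Introduction

This paper carries out a part of the program set by Benzoni-Gavage, Mietka and Rodrigues in [BGMR21], namely the construction of dispersive shocks in the absence of Riemann invariants. We begin by describing the problem and what is known about it. As in [BGMR21], all statements concern modulation systems. We do not address the convergence of solutions of the original equations as dispersion vanishes.

## Hamiltonian systems and their modulations

We consider systems

$$\partial_t\mathbf U=\partial_x(\mathbf B\,\delta\mathcal H[\mathbf U]),\qquad \mathbf U\in\mathbb R^N,\quad N\in\{1,2\},\tag{1}$$

specified in Assumption 1. They include the Euler–Korteweg systems and the generalized Korteweg–de Vries (KdV) equations

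$$\partial_tv+V(v)\,\partial_xv+\partial_x^3v=0 .\tag{2}$$

Slow modulations of their periodic waves are described by Whitham's system of $N+2$ first-order equations. Its state space has a *harmonic edge*, where the amplitude vanishes, and a *soliton edge*, where the wavenumber vanishes.

The main results of [BGMR21] concern these edges. The averaged Hamiltonian extends to each of them as a $\mathcal C^2$ function of suitable variables $(k,\alpha,\mathbf M)$ (Theorem 4 there). Two characteristic speeds merge at each edge, and their splitting is computed to leading order (Theorems 7 and 8 there).

## The Gurevich–Pitaevskii problem

Following [GP73], a *dispersive shock* is a rarefaction wave of the modulation system that runs from one edge to the other. The Gurevich–Pitaevskii problem asks for a self-similar pattern of such shocks and of dispersionless rarefaction waves joining two given states.

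For integrable equations one solves it with Riemann invariants [Whi65, GP73, EH16]. For KdV, strict hyperbolicity and genuine nonlinearity are due to Levermore [Lev88]. For other equations, these two properties have been examined near the edges or model by model, often numerically; see for instance [BHIS21, TGS20, HV26]. We know of no existence theorem for dispersive shocks that dispenses with Riemann invariants.

The expansions of [BGMR21] do not give such a theorem. They provide no differential equation for rarefaction curves at the edges. They are also not uniform near the corner where the two edges meet, which is where weak shocks live.

## The fitting method

El [El05] introduced a widely used method which, assuming that the shock exists, predicts its edge speeds from the linear dispersion relation. For systems it includes the jump condition of Gurevich and Meshcherkin [GM84]; see also [Hoe14]. Deciding whether this method is valid is singled out in [BGMR21] as a key problem.

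The closest result we know is due to Congy, El, Gavrilyuk, Hoefer and Shyue [CEGHS25]. For the Serre–Green–Naghdi equations, they show that El's conjugate wavenumber only approximates the true invariant of the soliton-limit system. That is a comparison of two objects defined on the soliton edge. Here the predictions are compared with the shock itself.

## Main results

- Theorem 1 shows that the averaged Hamiltonian is $\mathcal C^\infty$ up to both edges, under the hypotheses of [BGMR21]. It is never analytic at the soliton edge.
- Theorem 2 desingularizes the merging fields, and shows that they are transverse to the edges and genuinely nonlinear near them.
- Theorem 3 gives a hyperbolicity criterion at arbitrary amplitude when $N=1$. It covers every periodic wave of (2) on whose range $V$ is concave and nonconstant.
- Theorem 4 constructs shocks with arbitrary jump for (2) when $V$ is a Pick function, such as $v^p$ with $0<p\le1$, $\ln v$, or $v/(1+v)$.
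- Theorem 5 and Corollary 1 solve the Gurevich–Pitaevskii problem for small data in the whole class (1), under the hypotheses of Lax's classical theorem [Lax57].
- Theorems 6 and 7 compute the leading errors of the fitting method. For (2), the method is exact for weak shocks if and only if $V$ is a polynomial of degree at most two.

**Notation.** Smooth means $\mathcal C^\infty$. Symmetric matrices are identified with bilinear forms, $f[\cdot,\dots,\cdot]$ denotes divided differences, and $\lesssim$ is inequality up to a constant factor.

# 2 Modulated equations and their edges

## 2.1 General framework

**Assumption 1.** *The functions $f$, $\kappa>0$, $\tau>0$ are smooth on an open interval, $b\ne0$, and $e=\frac12\kappa(v)v_x^2+f(v)$. Either $N=1$, $\mathbf U=v$, $\mathcal H=e$, $\mathbf B=b$, or*

$$N=2,\qquad \mathbf U=(v,u),\qquad \mathcal H=\tfrac12\tau(v)u^2+e,\qquad \mathbf B=\begin{pmatrix}0&b\\ b&0\end{pmatrix}.$$

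Equation (2) corresponds to $N=b=\kappa=1$ and $V=-f''$. The *dispersionless system* is $\partial_T\mathbf U=\partial_X(\mathbf B\nabla_{\mathbf U}\mathcal H(\mathbf U,0))$.

Set $\mathcal Q(\mathbf U)=\frac12\mathbf U\cdot\mathbf B^{-1}\mathbf U$ and, for $\mathbf p=(\mu,c,\boldsymbol\lambda)\in\mathbb R^{N+2}$,

$$\mathcal F(\mathbf U;\mathbf p)=\mathcal H(\mathbf U,0)+c\,\mathcal Q(\mathbf U)+\boldsymbol\lambda\cdot\mathbf U+\mu,\qquad F(v;\mathbf p)=\mathcal F(\mathbf U(v);\mathbf p).$$

Here $\mathbf U(v)=v$ if $N=1$. If $N=2$, then $\mathbf U(v)=(v,g(v;\mathbf p))$, where $g=-(cv/b+\lambda_2)/\tau$ minimizes $\mathcal F$ in $u$. Profiles of speed $c$ solve $\frac12\kappa v_x^2=F$, $\mathbf U=\mathbf U(v)$. A periodic wave is thus given by $\mathbf p$ and two simple zeros $v_2<v_3$ of $F$ between which $F>0$. We denote its period by $\Xi=1/k$, averages by $\langle\cdot\rangle$, and put $\mathbf M=\langle\mathbf U\rangle$.

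We recall the following from [BGMR21, Section 2]. The action $\Theta(\mathbf p)=2\int_{v_2}^{v_3}\sqrt{2\kappa F}\,\mathrm dv$ satisfies $\nabla\Theta=\Xi\,(1,\langle\mathcal Q\rangle,\mathbf M)$. The modulation system is

$$\nabla^2\Theta\,(\partial_T+c\,\partial_X)\mathbf p+\Xi\,\mathbb S\,\partial_X\mathbf p=0,\qquad \mathbb S(\dot{\mathbf p},\dot{\mathbf p})=\dot{\boldsymbol\lambda}\cdot\mathbf B\dot{\boldsymbol\lambda}-2\dot\mu\dot c .\tag{3}$$

The remaining averaged variable and the averaged Hamiltonian are

$$\alpha=\frac{\langle\mathcal Q\rangle-\mathcal Q(\mathbf M)}k=-\frac{\nabla\Theta\cdot\mathbb S^{-1}\nabla\Theta}{2\,\Xi},\qquad \mathrm H=\langle\mathcal H\rangle=k\,(\Theta-\mathbf p\cdot\nabla\Theta).\tag{4}$$

Solutions of (3) satisfy the averaged conservation laws of $\mathbf U$, $\mathcal Q$ and $\mathcal H$, as well as

$$\partial_Tk+\partial_X(kc)=0,\qquad \partial_T\alpha+\partial_X(\alpha c-\Theta)=0 .\tag{5}$$

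The characteristic speeds $s$ and eigenvectors $\mathbf R$ of (3) are given by

$$\nabla^2\Theta\,\mathbf R=\sigma\,\mathbb S\,\mathbf R,\qquad s=c+\Xi/\sigma .\tag{6}$$

We call $\sigma$ an *eigenvalue* and $s$ a *speed*. The first component of (6) reads $\mathrm d\Xi(\mathbf R)=-\sigma\,\mathrm dc(\mathbf R)$. Hence, for a simple real $\sigma\ne0$,

$$\mathrm ds(\mathbf R)=-\frac{\Xi}{\sigma^2}\,\mathrm d\sigma(\mathbf R),\qquad \mathrm d\sigma(\mathbf R)=\frac{\mathrm d^3\Theta(\mathbf R,\mathbf R,\mathbf R)}{\mathbb S(\mathbf R,\mathbf R)} .\tag{7}$$

The field is *genuinely nonlinear* where $\mathrm ds(\mathbf R)\neq0$.

## 2.2 Edges

At a point of the *harmonic edge*, $v_2=v_3$ is a nondegenerate maximum of $F$. At a point of the *soliton edge*, one of $v_2,v_3$ is a nondegenerate minimum of $F$ and the other is a simple zero. In both cases the critical point persists as a smooth function $v_e(c,\boldsymbol\lambda)$. We call $\mathbf U_e=\mathbf U(v_e)$ the *edge state*.

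**Definition 1.** A *dispersive shock* is a continuous family of waves indexed by $s\in[s_-,s_+]$, with one end on each edge, such that for $s_-<s<s_+$ the waves are periodic, $\mathbf p$ is $\mathcal C^1$ with $\mathbf p'\neq0$, and $\mathbf p(X/T)$ solves (3). It joins the edge states $\mathbf U_\pm$ found at $s_\pm$.

Near an edge put $h=\pm F(v_e)$, with the upper sign at the harmonic edge. Periodic waves then correspond to $h>0$, and $(h,c,\mathbf U_e)$ are local coordinates. Let

$$\mathbf n=\mathbb S^{-1}\nabla h=\mp\,(\mathcal Q(\mathbf U_e),\,1,\,-\mathbf B^{-1}\mathbf U_e).$$

Moving $\mathbf p$ along $\mathbf n$ adds a multiple of $\mathcal Q(\mathbf U-\mathbf U_e)$ to $\mathcal F$. Thus $\mathbf n=\mp\partial_c$ in these coordinates, and

$$\mathrm dh(\mathbf n)=0,\qquad\nabla^2h\,\mathbf n=0 .\tag{8}$$

The next lemma is an all-order version of the expansions of [BGMR20].

**Lemma 1.** *There are functions $\mathfrak a$ and $\mathfrak b>0$, smooth up to $h=0$, such that*

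$$\Theta=\mathfrak b\,h\quad\text{(harmonic edge)},\qquad\Theta=\mathfrak a+\mathfrak b\,h\ln h\quad\text{(soliton edge)}.$$

*On the edge, $\mathfrak b$ equals $2\pi\sqrt{\kappa/|F_{vv}|}$ in the first case and $\sqrt{\kappa/|F_{vv}|}$ in the second. If $F$ and $\kappa$ depend smoothly on further parameters, so do $\mathfrak a$ and $\mathfrak b$.*

*Proof.* Choose a Morse coordinate $y$ near $v_e$, so that $F=\pm(h-y^2)$. Write $\sqrt{2\kappa}\,|\mathrm dv|=A(y)|\mathrm dy|$, where $A(0)=2\sqrt{\kappa/|F_{vv}|}$. By Whitney's theorem on even functions, $A=A_0(y^2)+yA_1(y^2)$ with $A_0,A_1$ smooth.

In the harmonic case, $\Theta=2h\int_{-1}^1A_0(hz^2)\sqrt{1-z^2}\,\mathrm dz$, which proves the claim.

In the soliton case, orient $y$ so that the wave lies in $y>0$ and cut $A$ off near $0$. Up to a smooth function, $\Theta$ is then

$$\int_0^1A_1(h+t)\sqrt t\,\mathrm dt+\int_0^1A_0(h+t)\sqrt{\frac t{h+t}}\,\mathrm dt .$$

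The first integral is smooth. In the second, expand $A_0$ by Taylor's formula to order $n$. The monomial of degree $j$ contributes a smooth function plus a multiple of $h^{j+1}\ln h$, which is $\frac12A(0)\,h\ln h$ for $j=0$. The remainder contributes a $\mathcal C^{n-1}$ function. Borel's lemma gives $\mathfrak b$ such that $\Theta-\mathfrak bh\ln h$ is $\mathcal C^n$ for every $n$. □

On the soliton edge, $\mathfrak a$ is the Boussinesq moment $\mathcal M(c,\mathbf U_e)$, so that $\mathrm d^2\mathfrak a(\mathbf n,\mathbf n)=\partial_c^2\mathcal M$.

On the harmonic edge, set $\mathbf r=\mathbf U'(v_e)$ and $w_0=\mathbf r\cdot\mathbf B^{-1}\mathbf r$, as in [BGMR21]. At fixed $\mathbf U_e$ we have $\partial_cF_{vv}(v_e)=w_0$, whence

$$\sigma_0:=\mathrm d\mathfrak b(\mathbf n)=-\frac{\mathfrak b\,w_0}{2|F_{vv}|},\qquad \alpha=-\sigma_0h+\mathcal O(h^2).\tag{9}$$

The second formula follows from (4) and (8).

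# 3 Structure of the modulation system at the edges

## 3.1 Extending the averaged Hamiltonian

**Theorem 1.** *Consider a harmonic edge point where $w_0\neq0$, or a soliton edge point where $\partial_c^2\mathcal M\neq0$. Near it, $(k,\alpha,\mathbf M)$ are coordinates, and $\mathrm H$ is a $\mathcal C^\infty$ function of them up to the edge.*

*Proof.* At the harmonic edge, $k,\alpha,\mathbf M,\mathrm H$ are smooth in $(h,c,\mathbf U_e)$ by Lemma 1. At $h=0$ we have $(k,\alpha,\mathbf M)=(1/\mathfrak b,0,\mathbf U_e)$. By (9), $\partial_c\mathfrak b=\partial_h\alpha=-\sigma_0\ne0$ there, so the inverse function theorem applies.

At the soliton edge, use the variable $t=-1/\ln h$. Then $h=e^{-1/t}$ is smooth, and so are $\Theta$ and

$$t\nabla\Theta=-\nabla(\mathfrak bh)+t(\nabla\mathfrak a+\mathfrak b\nabla h).$$

The first component $t\,\Xi$ equals $\mathfrak b$ at $t=0$. Therefore $k$, $\mathbf M$, $\langle\mathcal Q\rangle$ and $\mathrm H$ are smooth in $(t,c,\mathbf U_e)$, and $k/t$ is smooth and positive. Since $\langle\mathcal Q\rangle-\mathcal Q(\mathbf M)$ vanishes at $t=0$, $\alpha$ is smooth as well. By (4) and (8), $(k,\alpha,\mathbf M)=(0,\partial_c\mathcal M,\mathbf U_e)$ at $t=0$. The inverse function theorem applies again. □

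## 3.2 Desingularizing the eigenfields

We call a soliton edge point *regular* if $\partial_c^2\mathcal M>0$. We call a harmonic edge point *regular* if $\sigma_0$ is a nonzero eigenvalue of algebraic multiplicity two, and the nearby eigenvalues satisfy $\lim(\sigma_+-\sigma_-)^2/h>0$. By Corollary 5 and Theorem 7 of [BGMR21], this holds when $w_0\Delta_{MI}>0$, where $\Delta_{MI}$ is the modulational index defined there.

Set $\delta=\sqrt h$ and $\zeta=(c,\boldsymbol\lambda)$.

**Theorem 2.** *Near a regular edge point, the two speeds that merge on the edge are real and simple for $\delta>0$. For each of them, the integral curves of the field solve an equation $\mathrm d\zeta/\mathrm d\delta=Y$, and the following holds.*

<u>Harmonic edge</u> *The functions $Y$ and $s$ are smooth in $(\delta,\zeta)$. Along integral curves, $\mathrm ds/\mathrm d\delta\ne0$ up to the edge.*

<u>Soliton edge</u> *The functions $Y$ and $s$ are smooth functions of $(\delta,\delta\ln\delta,\zeta)$. Along integral curves,*

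$$\mathrm ds/\mathrm d\delta\sim\pm2\sqrt{\mathfrak b/\partial_c^2\mathcal M}\;|\ln\delta| .$$

*Moreover, the polynomial $\mathcal P(z)=h|\ln h|^{-N}\det(\nabla^2\Theta-z\,\Xi\,\mathbb S)$ and all its $\zeta$-derivatives extend continuously to $\delta=0$, where $\mathcal P$ has degree $N$.*

*In particular, each of the two fields is genuinely nonlinear near the edge and has exactly one integral curve ending at the given point.*

The proof uses only Lemma 1, (7), (8) and $\partial_\mu h=\pm1$. It therefore applies to families, with the additional parameters included in $\zeta$.

*Proof.* By (8),

$$\nabla^2(\mathfrak bh)\,\mathbf n=\mathrm d\mathfrak b(\mathbf n)\,\nabla h+h\,\nabla^2\mathfrak b\,\mathbf n .\tag{10}$$

*Harmonic edge.* The operator $\mathbb L=\mathbb S^{-1}\nabla^2\Theta$ is smooth and $\mathbb S$-symmetric. Its spectral plane for the eigenvalues near $\sigma_0$ is smooth and $\mathbb S$-nondegenerate. On the edge this plane contains the null vector $\mathbf n$, by (10). It thus has a smooth basis of null vectors $\mathbf n',\mathbf n^*$, with $\mathbb S(\mathbf n',\mathbf n^*)=1$ and $\mathbf n'=\mathbf n+h\mathbf v$ for a smooth $\mathbf v$. By symmetry and (10),

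$$\mathbb L\mathbf n'=\bar\sigma\,\mathbf n'+h\beta\,\mathbf n^*,\qquad\mathbb L\mathbf n^*=\beta^*\mathbf n'+\bar\sigma\,\mathbf n^*,$$

with smooth coefficients. Since $\mathbf n'$ is null, $\mathbb S(\mathbf n,\mathbf v)=\mathcal O(h)$. Computing $h\beta=\mathrm d^2\Theta(\mathbf n',\mathbf n')$ with (10), we find on the edge

$$\bar\sigma=\sigma_0,\qquad\beta=\mathrm d^2\mathfrak b(\mathbf n,\mathbf n),\qquad\beta^*=\mathrm d^2\Theta(\mathbf n^*,\mathbf n^*).\tag{11}$$

Regularity means $\beta\beta^*>0$. The eigenvectors and eigenvalues are

$$\mathbf R=\mathbf n'+\delta x\,\mathbf n^*,\qquad\sigma=\bar\sigma+\delta x\beta^*,\qquad x=\pm\sqrt{\beta/\beta^*}.$$

The function $\mathrm d\delta(\mathbf R)=\mathrm dh(\mathbf R)/(2\delta)$ is smooth in $(\delta,\zeta)$ and equals $x/2\neq0$ on the edge. This gives the equation for integral curves. Finally, on the edge,

$$\mathrm d\sigma(\mathbf R)=\mathrm d\sigma_0(\mathbf n)+\tfrac12x^2\beta^*=\tfrac32\beta\neq0,$$

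and (7) concludes.

*Soliton edge.* Lemma 1 gives

$$\nabla^2\Theta=\frac{\mathfrak b}h\,\nabla h\otimes\nabla h+\ln h\;\nabla^2(\mathfrak bh)+\mathbb O,$$

with $\mathbb O$ smooth and $\mathbb O(\mathbf n,\mathbf n)=\mathrm d^2\mathfrak a(\mathbf n,\mathbf n)$. Choose a smooth frame $\mathbf n,\mathbf n^*,\mathbf e_1,\dots,\mathbf e_N$, where $\mathbf n^*$ is null, $\mathbb S(\mathbf n,\mathbf n^*)=1$, and the $\mathbf e_j$ are $\mathbb S$-orthogonal to $\mathbf n$ and $\mathbf n^*$. We seek

$$\mathbf R=\mathbf n+\delta\,(x\,\mathbf n^*+\mathbf e),\qquad\sigma=\varsigma/\delta,\qquad \mathbf e\in\operatorname{span}(\mathbf e_j).$$

Test (6) against $\mathbf n$, $\delta\mathbf n^*$ and $\mathbf e_j$, and use (10). This gives

$$\varsigma x=\mathbb O(\mathbf n,\mathbf n)+\cdots,\qquad\varsigma=\mathfrak b\,x+\cdots,\qquad\varsigma\,\mathbb S(\mathbf e,\mathbf e_j)=\mathbb O(\mathbf n,\mathbf e_j)+\cdots .$$

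The dots are smooth functions of $(x,\mathbf e,\zeta,\delta,\delta\ln\delta)$ that vanish when the last two arguments do. Without them there are two nondegenerate solutions, with $x=\pm\sqrt{\partial_c^2\mathcal M/\mathfrak b}$. We apply the implicit function theorem, treating $\delta\ln\delta$ as an independent variable. Since $\mathrm d\delta(\mathbf R)=x/2$, we obtain $Y$.

Next, $\Xi-2\,\partial_\mu(\mathfrak bh)\ln\delta$ is smooth. So $s=c+\delta\,\Xi/\varsigma$ is smooth in $(\delta,\delta\ln\delta,\zeta)$. Its derivative in the second argument is $-2/x$ on the edge, which gives the equivalent of $\mathrm ds/\mathrm d\delta$.

Lastly, write $\nabla^2\Theta-z\,\Xi\,\mathbb S$ in the frame $(\mathbf n,\ \delta\mathbf n^*,\ |\ln h|^{-1/2}\mathbf e_j)$. Together with its $\zeta$-derivatives, it converges to the block diagonal matrix with blocks

$$\partial_c^2\mathcal M,\qquad\mathfrak b,\qquad-\big(\nabla^2(\mathfrak bh)+z\,\mathfrak b\,\mathbb S\big)\big|_{\operatorname{span}(\mathbf e_j)} .$$

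This proves the assertion on $\mathcal P$. □

**Remark 1.** If $\partial_c^2\mathcal M<0$, the same proof gives two nonreal speeds. For either sign, two speeds differ from $c$ by $\mathcal O(\delta\ln\delta)$, which is exponentially small in $1/k$. Let $\mathbb W$ be the characteristic matrix in the variables $(k,\alpha,\mathbf M)$. Then $\det(\mathbb W-c)$ is flat at $k=0$, and it is nonzero for $k>0$ by (6). By [BGMR21, Theorem 1], $\mathbb W$ is a constant matrix times $\nabla^2\mathrm H$, and $c=-\partial_\alpha\mathrm H/k$. Hence $\mathrm H$ is not analytic at $k=0$, even for analytic data.

Dispersive shocks can only use the merging fields.

**Lemma 2.** *Along a dispersive shock, $|\sigma|/\Xi\to\infty$ at the soliton end. At the harmonic end, $\sigma\to\sigma_0$ provided that $w_0\ne0$.*

*Proof.* For self-similar solutions, (5) reads

$$\big(k(s-c)\big)'=k,\qquad\big(\alpha(s-c+\Theta/\alpha)\big)'=\alpha .$$

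If $s-c$ had a nonzero limit at the soliton end, then $y=k(s-c)$ would satisfy $|y'|\lesssim|y|$ and tend to $0$. By Grönwall's lemma $y$ would vanish identically, which is absurd. So $\Xi/\sigma=s-c\to0$. The same argument at the harmonic end gives $s-c+\Theta/\alpha\to0$, and $\Theta/\alpha\to-\mathfrak b/\sigma_0$ by (9). □

# 4 Scalar equations at arbitrary amplitude

In this section $N=1$, and we rescale time so that $b=1$. We identify a tangent vector $\dot{\mathbf p}$ with the polynomial

$$P(v)=\dot F=\dot\mu+\dot\lambda v+\tfrac12\dot c\,v^2 .$$

Then $\mathbb S(P,P)$ is the discriminant of $P$. For a periodic wave we write

$$d=v_3-v_2,\qquad \omega=(v-v_2)(v_3-v),\qquad F=\omega\,G,\qquad\chi=G^{1/2}\kappa^{-1/6}.$$

## 4.1 A criterion for hyperbolicity

**Lemma 3.** *For all polynomials $P,Q$ of degree at most two,*

$$\mathrm d^2\Theta(P,Q)=\frac{2\sqrt2}{d^2}\int_{v_2}^{v_3}\big(PQ\,\chi^{-3}\big)''\,\omega^{1/2}\,\mathrm dv,\tag{12}$$

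$$\mathrm d^3\Theta(P,P,P)=\frac{4\sqrt2}{3d^4}\int_{v_2}^{v_3}\big(P^3\sqrt\kappa\,G^{-5/2}\big)''''\,\omega^{3/2}\,\mathrm dv .\tag{13}$$

*Proof.* By approximation we may take $f$ and $\kappa$ analytic. Then $\Theta=\oint\sqrt{2\kappa F}\,\mathrm dv$ on a fixed contour around $[v_2,v_3]$. The left-hand sides are therefore

$$-\tfrac{\sqrt2}4\oint\sqrt\kappa\,PQ\,F^{-3/2}\,\mathrm dv\qquad\text{and}\qquad\tfrac{3\sqrt2}8\oint\sqrt\kappa\,P^3F^{-5/2}\,\mathrm dv .\tag{14}$$

Use $(\omega^{1/2})''=-(d/2)^2\omega^{-3/2}$ and $(\omega^{3/2})''''=9(d/2)^4\omega^{-5/2}$, integrate by parts, and shrink the contour. □

**Theorem 3.** *If $\chi''<0$ on $[v_2,v_3]$, then the eigenvalues are real and can be labelled so that*

$$\sigma_2<\sigma_3<0<\sigma_1 .$$

*Thus $\nabla^2\Theta$ is invertible and the modulation system is strictly hyperbolic, with speeds $s_3<s_2<c<s_1$. The eigenvector of the middle speed $s_2$ has negative discriminant.*

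*For (2), this applies to every periodic wave on whose range $V$ is concave and nonconstant.*

*Proof.* The nonzero null vectors of $\mathbb S$ are the polynomials $\pm\ell^2$ with $\ell\neq0$ affine. We have

$$\big(\ell^4\chi^{-3}\big)''=12\,\ell^2\chi^{-5}(\ell'\chi-\ell\chi')^2-3\,\ell^4\chi^{-4}\chi'' .\tag{15}$$

By (12), $\mathrm d^2\Theta$ is positive on all these vectors. Finsler's lemma [Fin37] says that in this situation $\mathrm d^2\Theta-t\,\mathbb S$ is positive definite for some real $t$. The two forms are then simultaneously diagonalizable. Since $\mathbb S$ has signature $(2,1)$, we get $\sigma_2<t<\sigma_3\le\sigma_1$, with $\mathbb S$ negative on the eigenvector of $\sigma_2$.

The sum of the eigenvalues is $\Theta_{\lambda\lambda}-2\Theta_{\mu c}$, which vanishes by (12). Hence $\sigma_2<0<\sigma_1$. If $\sigma_3$ were nonnegative, $\mathrm d^2\Theta$ would be nonnegative. However, $\mathrm d^2\Theta(\omega,\omega)<0$ by (14).

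For (2), the Hermite–Genocchi formula gives

$$G(v)=-f[v_2,v_3,v]-\tfrac c2=\tfrac12\big(\overline V(v)-c\big),\tag{16}$$

where $\overline V(v)$ is the mean of $V(t_1v_2+t_2v_3+t_3v)$ over the simplex $t_i\geq0$, $\sum t_i=1$. So either $G''<0$ on $[v_2,v_3]$, or $G$ is affine and nonconstant there. In both cases $(\sqrt G)''<0$. □

**Remark 2.** For (2), strict hyperbolicity implies spectral modulational stability [BHJ16, Theorem 4.4]. The choice $\ell=1$ above gives monotonicity of the period, in the spirit of Schaaf's criterion [Sch85].

## 4.2 Shocks of arbitrary size

A *Pick function* on $(0,\infty)$ is a real function that extends holomorphically to $\mathbb C\setminus(-\infty,0]$ and maps the open upper half-plane into itself. Such a function has positive derivative and is concave [SSV12].

**Theorem 4.** *Consider (2), with $V'>0$ and $V''\le0$ on $(0,\infty)$.*

1. *Every solitary wave is the end of exactly one integral curve of the middle field, and the other end of this curve lies on the harmonic edge.*
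2. *For all $v_->v_+>0$, at least one of these curves has harmonic edge state $v_-$ and soliton edge state $v_+$.*
3. *If $V$ is a Pick function, the middle field is genuinely nonlinear everywhere. All these curves are then dispersive shocks, with the harmonic edge on the left.*

By (16), $G$ is increasing and concave. Periodic waves are parametrized by the triples $(v_2,v_3,c)$ with $0<v_2<v_3$ and $G(v_2)>0$. The harmonic edge is $v_2=v_3$ and the soliton edge is $G(v_2)=0$. We need two lemmas.

**Lemma 4.** *Under the assumptions of Theorem 4, every edge point is regular, and the middle field is one of the two merging fields.*

*Proof.* At the soliton edge, $\partial_c^2\mathcal M$ is the limit of $\mathrm d^2\Theta(\mathbf n,\mathbf n)$, with $\mathbf n=\frac12(v-v_e)^2$. It is positive by (12), (15) and Fatou's lemma.

At the harmonic edge, $\sigma_0\neq0$ is a multiple eigenvalue, because its eigenvector $\mathbf n$ is null. It is exactly double because the trace vanishes. In (11), $\beta>0$ since $\mathfrak b=2\pi(V(v_e)-c)^{-1/2}$ has positive second derivative in $c$. Also $\mathbf n^*=\pm\ell^2$ with $\ell(v_e)\ne0$. Letting $d\to0$ in (12) and using (15) gives $\beta^*>0$.

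At both edges $\mathbb S(\mathbf R,\mathbf R)=2\delta x+\mathcal O(\delta^2)$, so one merging field has negative discriminant. □

**Lemma 5.** *Under the assumptions of Theorem 4, let $\mathcal K\subset(0,\infty)$ be compact. Along the middle field, with constants depending only on $V$ and $\mathcal K$:*

- *if $[v_2,v_3]\subset\mathcal K$ and $-c$ is large, then $|\dot c|\lesssim\sqrt{|c|/d}\;|\dot d|$;*
- *if $v_2\in\mathcal K$ and $d\ge1$, then $|\dot v_3|\lesssim\sqrt d\;|\dot v_2|$.*

The proof of Lemma 5 is in Appendix A.

*Proof of Theorem 4.* 1. For all $v^s>v_+>0$ there is one solitary wave with endstate $v_+$ and crest $v^s$, and there are no others. By Lemma 4 and Theorem 2, exactly one middle curve leaves it. Along this curve $\dot F$ is a negative definite quadratic polynomial. Hence $F$ decreases pointwise, $v_2$ increases, and $v_3$ and $c$ decrease.

By the first bound of Lemma 5, $c$ stays bounded. So $(v_2,v_3,c)$ has a limit at the far end of the maximal curve, and this limit is not a periodic wave. Nor can it satisfy $G(v_2)=0$: this would force $F>0$ on $(0,v_2)$, whereas $F(v_+)<0$. The limit is therefore a harmonic edge point, whose state $v_-$ lies in $(v_+,v^s)$.

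2. Fix $v_+$. By Theorem 2 at both ends, $v_-$ depends continuously on $v^s$. It tends to $v_+$ as $v^s\to v_+$. If $v_-\le R$, then $v_2\in[v_+,R]$ along the whole curve, and the second bound of Lemma 5 bounds $v^s$ in terms of $R$. Thus $v_-\to\infty$ as $v^s\to\infty$, and every value $v_->v_+$ is attained.

3. By (16), $G$ is a Pick function. It is positive on $(v_2-\eta,\infty)$ for some $\eta>0$. Hence $G^{-5/6}$ is holomorphic off $(-\infty,v_2-\eta]$, positive on the rest of the real axis, and has negative imaginary part in the upper half-plane. These properties characterize Stieltjes functions [SSV12, Chapter 7]. With $t=v-v_2$, this means

$$G^{-5/6}=\int_{[0,1/\eta]}\frac{\mathrm d\rho(\xi)}{1+\xi t}$$

for a finite positive measure $\rho$. Now $\prod_{i=1}^3(1+\xi_it)^{-1}$ is the mean of $(1+\xi t)^{-3}$ over the convex combinations $\xi$ of $\xi_1,\xi_2,\xi_3$. Cubing, we see that $G^{-5/2}$ is a positive superposition of the functions $(1+\xi t)^{-3}$, $\xi\in[0,1/\eta]$.

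Let $P$ be positive definite. Put $y=t/(1+\xi t)$ and $P=(1+\xi t)^2\widetilde P(y)$. Then $\widetilde P$ is a positive definite quadratic polynomial, and Bol's identity for Möbius changes of variable gives

$$\partial_t^4\big[P^3(1+\xi t)^{-3}\big]=(1+\xi t)^{-5}\,\partial_y^4\big[\widetilde P^3\big].$$

This is positive, because $\partial_y^4(1+y^2)^3=72+360y^2$. By (13), $\mathrm d^3\Theta(P,P,P)>0$. By (7), $s_2$ has positive derivative in the direction of its positive eigenvector, which points from the harmonic edge to the soliton edge. We may therefore parametrize the curves by $s=s_2$. □

**Remark 3.** Some hypothesis is needed at large amplitude. For $V=v^p$ with an integer $p\ge5$, solitary waves on the zero background have $\mathcal M=Cc^{1/2+2/p}$ with $C>0$, so $\partial_c^2\mathcal M<0$. By Lemma 2 and Remark 1, no dispersive shock ends at or near them. We do not know whether the curve in item 2 is unique, or whether item 3 holds for all increasing concave $V$.

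# 5 Weak dispersive shocks

We return to the whole class of Assumption 1. Let $c_*(\mathbf U)$ be a simple real characteristic speed of the dispersionless system near a state $\mathbf U_*$. Let $\mathbf r(\mathbf U)$ be its eigenvector with first component $1$; this normalization is possible because $\tau>0$. Simplicity gives $w:=\mathbf r\cdot\mathbf B^{-1}\mathbf r\neq0$. We assume genuine nonlinearity:

$$\nu:=\mathrm dc_*(\mathbf r)\neq0 .$$

For $\mathbf U_\circ$ near $\mathbf U_*$, let $\mathbf p_\circ$ be the parameter for which $c=c_*(\mathbf U_\circ)$ and both $\mathcal F$ and $\nabla_{\mathbf U}\mathcal F$ vanish at $\mathbf U_\circ$. Differentiating $(\nabla_{\mathbf U}^2\mathcal H+c_*\mathbf B^{-1})\mathbf r=0$ along $\mathbf r$ shows that

$$F(v;\mathbf p_\circ)=\Gamma_\circ(v-v_\circ)^3+\mathcal O\big((v-v_\circ)^4\big),\qquad\Gamma_\circ=-\nu w/6 .$$

Using the symmetries $x\to-x$ and $\mathbf U\to-\mathbf U$, we arrange that $w>0$ and $\nu>0$.

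We call a wave, periodic or on an edge, *weak* if $(\mathbf p,v_2,v_3)$ is sufficiently close to $(\mathbf p_*,v_*,v_*)$. Then $F$ has exactly three zeros $v_1\le v_2\le v_3$ near $v_*$, counted with multiplicity.

**Theorem 5.** *In this setting the following holds.*

1. *At every weak periodic wave, $\nabla^2\Theta$ is invertible and the modulation system is strictly hyperbolic. Three speeds are close to $c_*$, and the middle one is genuinely nonlinear.*
2. *For $\mathbf U_+$ near $\mathbf U_*$ and small $\varepsilon>0$, there is a dispersive shock whose right end is the solitary wave with endstate $\mathbf U_+$ and amplitude $v_3-v_2=2\varepsilon$. Its data are smooth in $(\mathbf U_+,\varepsilon)$ up to $\varepsilon=0$ and satisfy, with coefficients evaluated at $\mathbf U_+$,*
$$\mathbf U_-=\mathbf U_++\varepsilon\mathbf r+\mathcal O(\varepsilon^2),\qquad s_-=c_*-\nu\varepsilon+\mathcal O(\varepsilon^2),\qquad s_+=c_*+\tfrac23\nu\varepsilon+\mathcal O(\varepsilon^2).$$
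3. *There are no other dispersive shocks made of weak waves.*

*Proof.* *Step 1: rescaling.* Given $\mathbf U_\circ$ and $\varepsilon>0$, define $\hat{\mathbf p}$ by

$$\mathcal F(\mathbf U_\circ+\varepsilon\hat{\mathbf U};\mathbf p)=\mathcal F(\mathbf U_\circ+\varepsilon\hat{\mathbf U};\mathbf p_\circ)+\varepsilon^3\big(\hat\mu+\hat{\boldsymbol\lambda}\cdot\hat{\mathbf U}+\hat c\,\mathcal Q(\hat{\mathbf U})\big).$$

This affine change of parameters multiplies $\mathbb S$ by $\varepsilon^4$. Put $v=v_\circ+\varepsilon y$, $F=\varepsilon^3\hat F$, $\Theta=\varepsilon^{5/2}\hat\Theta$ and $s=c_*(\mathbf U_\circ)+\varepsilon\hat s$. Then (6) keeps its form. For $N=2$, with $\hat g=(g(v;\mathbf p_\circ)-u_\circ)/\varepsilon$, minimization in $u$ gives

$$\hat F=\varepsilon^{-3}F(v;\mathbf p_\circ)+\hat\mu+\hat\lambda_1y+\Big(\hat\lambda_2+\frac{\hat cy}b\Big)\hat g-\frac{\varepsilon}{2\tau(v)}\Big(\hat\lambda_2+\frac{\hat cy}b\Big)^2 .\tag{17}$$

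For both values of $N$, $\hat F$ is smooth in all variables up to $\varepsilon=0$, where

$$\hat F=\Gamma_\circ y^3+\tfrac12w\,\hat c\,y^2+(\hat{\boldsymbol\lambda}\cdot\mathbf r)\,y+\hat\mu .$$

Relations (8) persist at $\varepsilon=0$ by continuity. Hence Theorem 2 applies with $(\varepsilon,\mathbf U_\circ)$ as parameters.

Let $y_1\le y_2\le y_3$ be the zeros of $\hat F$, with $y_1<y_3$. We use the coordinates

$$m=\frac{y_3-y_2}{y_3-y_1}\in[0,1],\qquad r_1=\frac{y_1+y_2}2,\qquad r_3=\frac{y_2+y_3}2,$$

and we set $\mathbf z=(r_1,r_3)$, completed by $\hat\lambda_2$ if $N=2$. Solving $\hat F[y_1]=\hat F[y_1,y_2]=\hat F[y_1,y_2,y_3]=0$ gives $\hat{\mathbf p}$ as a smooth function of $(m,\mathbf z,\varepsilon,\mathbf U_\circ)$. Near an edge, the two merging zeros have Morse coordinates $\pm\delta$. So $(m,\mathbf z)$ and $(\delta,\zeta)$ are smoothly equivalent there, and $\delta$ is a smooth positive multiple of $m$ or of $1-m$.

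*Step 2: the limit $\varepsilon=0$.* For $N=1$ the limit is the KdV problem. For $N=2$ it is the $\mathbb S$-orthogonal sum of the KdV problem and of the direction $\mathbf e=(0,0,-g_v,1)$. The function $\hat F$ is constant along $\mathbf e$, and $\mathbb S(\mathbf e,\mathbf e)=-b^2w\ne0$. This direction carries an eigenvalue $\sigma_4=0$.

Put $\Pi=\prod_i(y-y_i)$. By [Whi65] (see also Section 6.1), the KdV speeds are

$$\hat s_j=\hat c+\frac\nu3\,\frac{\Pi'(y_j)}{\langle y\rangle-y_j},\qquad\hat c=\frac\nu3(y_1+y_2+y_3),\tag{18}$$

and $r_1,r_3$ are constant along the middle field $j=2$. By Section 4 with $V$ linear, the three eigenvalues are simple and nonzero for $0<m<1$, the middle field is genuinely nonlinear, and the edge points are regular.

At $m=0$ the fields $2$ and $3$ merge, and $\sigma_1=-2\sigma_0\neq0$. At $m=1$ the fields $1$ and $2$ merge, and $\sigma_3/\hat\Xi$ has a nonzero limit by (18). So the roots of $\mathcal P$ on the soliton edge are real and simple.

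*Step 3: perturbation.* Let $\mathbf z$ range over a compact subset of $\{r_1<r_3\}$. Use Theorem 2 near $m=0$ and $m=1$, and perturbation of simple eigenvalues in between. By compactness, for small $\varepsilon$ and all $m\in(0,1)$, the eigenvalues are real and simple, the three speeds $\hat s_j$ are bounded, and the middle field is genuinely nonlinear. Its integral curves solve

$$\frac{\mathrm d\mathbf z}{\mathrm dm}=\mathbf Z(m,\mathbf z,\varepsilon,\mathbf U_\circ),\qquad\mathbf Z|_{\varepsilon=0}=0 .\tag{19}$$

Here $\mathbf Z$, $\hat s_2$ and all their derivatives in $(\mathbf z,\varepsilon,\mathbf U_\circ)$ are continuous for $m$ in the closed interval $[0,1]$.

If $N=2$, we must also check that $\sigma_4\neq0$ for $\varepsilon>0$. By (17), $\mathrm d\hat F(\mathbf e)=\mathcal O(\varepsilon)$ and $\mathrm d^2\hat F(\mathbf e,\mathbf e)=-\varepsilon/\tau$. First-order perturbation theory gives

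$$\sigma_4/\hat\Xi=\varepsilon/(b^2w\tau)+\mathcal O(\varepsilon^2).$$

The remainder is uniform up to $m=0$ by smoothness. It is uniform up to $m=1$ because $\sigma_4/\hat\Xi$ is a simple root of $\mathcal P$.

*Step 4: conclusion.* Given a weak wave, choose $\mathbf U_\circ=\mathbf U(v_2)$ and $\varepsilon=v_3-v_1$. At $v_2$ we have $F=0$, $F_v=\mathcal O(\varepsilon^2)$ and $F_{vv}=\mathcal O(\varepsilon)$. Up to a positive factor, $F_{vv}(v_2)$ is the value of $\det(\nabla_{\mathbf U}^2\mathcal H+c\,\mathbf B^{-1})$ at $\mathbf U_\circ$. Since $c_*$ is simple, $c-c_*(\mathbf U_\circ)=\mathcal O(\varepsilon)$. Thus $\hat{\mathbf p}$ is bounded and $y_3-y_1=1$. Step 3 proves item 1.

For item 2, take $\mathbf U_\circ=\mathbf U_+$. Solve (19) from $m=1$ with $r_1=0$, $r_3=1$ and, if $N=2$, $\hat\lambda_2=0$. The solution exists on $[0,1]$, is smooth in the parameters, and is constant at $\varepsilon=0$. By genuine nonlinearity it can be parametrized by its speed. At $\varepsilon=0$ the zeros move from $(-1,1,1)$ to $(0,0,2)$, and (18) gives $\hat s_-=-\nu$ and $\hat s_+=\frac23\nu$.

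A shock made of weak waves follows a single field, by item 1. By Lemma 2, this field is number $2$ or $3$ at the harmonic end, and number $1$ or $2$ at the soliton end. It is therefore the middle field, and uniqueness for (19) proves item 3. □

**Corollary 1.** *Suppose that the dispersionless system is strictly hyperbolic at $\mathbf U_*$, with genuinely nonlinear fields. Then any two states near $\mathbf U_*$ are joined by a unique self-similar pattern of $N$ weak elementary waves, one for each field, separated by constant states. Each elementary wave is a dispersive shock or a possibly trivial dispersionless rarefaction wave.*

*Proof.* We follow [Lax57]. For each field, rarefaction waves give a half-curve $\mathbf U_+=\mathbf U_-+\vartheta\mathbf r+\mathcal O(\vartheta^2)$ with $\nu\vartheta\ge0$. Theorem 5 gives such a half-curve with $\nu\vartheta\le0$, a condition that is invariant under the two symmetries used above. Both halves are smooth up to $\vartheta=0$, so together they define a $\mathcal C^1$ function of $(\mathbf U_-,\vartheta)$. Compose these $N$ maps in the order of the speeds. Since the eigenvectors form a basis, the inverse function theorem applies. □

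# 6 Accuracy of the fitting method

## 6.1 Edge speeds

Consider (2) with $V'>0$, and its dispersion relation $\Omega=V(v)K-K^3$. The fitting method [El05] solves

$$\frac{\mathrm dK}{\mathrm dv}=\frac{\partial_v\Omega}{V-\partial_K\Omega},\qquad K(v_+)=0,$$

and takes for $s_-$ the group velocity at $v_-$. It then solves the same equation for $\widetilde\Omega=V\widetilde K+\widetilde K^3$ with $\widetilde K(v_-)=0$, and takes for $s_+$ the ratio $\widetilde\Omega/\widetilde K$ at $v_+$. The outcome is

$$s_-^{\rm fit}=2V(v_+)-V(v_-),\qquad s_+^{\rm fit}=\tfrac13V(v_+)+\tfrac23V(v_-).$$

Let $\theta=\theta(m)$ be the mean value of the squared Jacobi function $\mathrm{cn}^2(\cdot\,|m)$, and set

$$I_-=\int_0^1\frac{12\,m(1-m)\,\theta}{(2-m)\theta-(1-m)}\,\mathrm dm,\qquad I_+=\int_0^1\frac{12\,m(1-m)\,\theta}{(1+m)\theta+(1-m)}\,\mathrm dm .$$

**Theorem 6.** *The weak dispersive shock of (2) with jump $\Delta=v_--v_+$ satisfies*

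$$s_\pm=s_\pm^{\rm fit}+C_\pm\,V'''(v_+)\,\Delta^3+\mathcal O(\Delta^4),$$

*where*

$$C_-=\frac{I_--8/3}{25}\ \ge\ \frac2{15},\qquad C_+=\frac{8/3-I_+}{75}\ \ge\ \frac1{45}.$$

*Each of the two fitted speeds is exact for all weak shocks with states in a given open interval if and only if $V$ is a polynomial of degree at most two there.*

*Proof.* We use the rescaled variables of Theorem 5 with $v_\circ=v_+$, and drop the hats. Write $F=\Pi\,\Gamma$ and $\pi_l=\Pi/(y-y_l)$. Since $\Gamma(y)=f[v_1,v_2,v_3,v_++\varepsilon y]$, we have for each $l$

$$\Gamma=\Gamma_{\rm aff}+\gamma\,\Gamma_\circ\,\pi_l+\mathcal O(\varepsilon^3),\qquad\gamma=\frac{\varepsilon^2\,V'''}{20\,V'},\tag{20}$$

where $\Gamma_{\rm aff}=\Gamma_\circ+\mathcal O(\varepsilon)$ is affine in $y$.

*Step 1: an adapted frame.* The motion $\dot y_l=-1$, $\dot y_i=1$ for $i\ne l$, corresponds to the polynomial

$$P_l=\Gamma(y_l)\pi_l-\sum_{i\neq l}\Gamma(y_i)\pi_i .$$

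For $\{i,j,l\}=\{1,2,3\}$, the function $P_iP_j-P_lF'$ vanishes at the three zeros. So we can define a smooth function $R_l$ by

$$P_iP_j=P_lF'-2P_l'F+R_lF .$$

For any $A$, the function $(AF'-2A'F)F^{-3/2}$ is a derivative. Hence (14) gives

$$\mathrm d^2\Theta(P_i,P_j)=-\tfrac12\,\Xi\,\langle R_l\rangle .\tag{21}$$

Below we write $t=y-y_l$, $\pi_l=t^2+a_lt+q_l$ and $t_l=\langle y\rangle-y_l$. Note that $q_l=\Pi'(y_l)$.

*Step 2: affine $\Gamma$.* In this case $\varpi=t\,\Gamma$ is a quadratic polynomial, and

$$P_l=\pi_l\varpi'-\pi_l'\varpi,\qquad P_i,\,P_j=-\Gamma(y_l)\,\pi_l\pm(y_i-y_j)\,\varpi .$$

The discriminant of a quadratic polynomial $A$ is $A'^2-2AA''$. It equals $\Gamma(y_l)^2$ for $\varpi$ and $(y_i-y_j)^2$ for $\pi_l$. It follows that $\mathbb S(P_i,P_j)=0$ and that

$$P_lF'-2P_l'F=\Gamma(y_l)^2\pi_l^2-(y_i-y_j)^2\varpi^2=P_iP_j .$$

Thus $R_l=0$ and the $P_l$ are eigenvectors. This recovers the classical Riemann invariants of the KdV and modified KdV equations [Whi65, DO76].

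When $\Gamma=\Gamma_\circ$, we have $P_l=\Gamma_\circ(q_l-t^2)$ and $P_l^2=F'^2-2F''F+4\Gamma_\circ tF$. Therefore

$$\mathbb S(P_l,P_l)=4\Gamma_\circ^2q_l,\qquad\mathrm d^2\Theta(P_l,P_l)=-2\,\Xi\,\Gamma_\circ t_l .\tag{22}$$

*Step 3: first variation.* For $\Gamma=\Gamma_\circ(1+\gamma\pi_l)$, the polynomial $P_l$ changes by $\gamma\Gamma_\circ q_l\pi_l$, and $P_i,P_j$ change by the opposite amount. To first order in $\gamma$, the definition of $R_l$ gives

$$R_l=\gamma\,\Gamma_\circ\,(t^3-a_lt^2-5q_lt-a_lq_l).$$

The unperturbed averages satisfy $\langle\Pi'\rangle=0$ and $\langle t\Pi'+2\Pi\rangle=0$, which eliminates $\langle t^2\rangle$ and $\langle t^3\rangle$. By (12), the entries of both forms depend smoothly on $\Gamma$. So (20), (21) and Step 2 yield, for fixed $m\in(0,1)$ and up to $\mathcal O(\varepsilon^3)$,

$$\mathbb S(P_i,P_j)=2\gamma\Gamma_\circ^2\,q_l(a_l^2-4q_l),\qquad\mathrm d^2\Theta(P_i,P_j)=-\tfrac15\gamma\,\Xi\,\Gamma_\circ\big[(3a_l^2-14q_l)t_l-a_lq_l\big].$$

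Write the middle eigenvector as $P_2+x_1P_1+x_3P_3$. Testing (6) against $P_j$ and using (22), we find for $\{j,l\}=\{1,3\}$

$$x_j=\frac\gamma{10}\;\frac{q_2\big[(3a_l^2-14q_l)t_l-a_lq_l\big]-5\,t_2\,q_l(a_l^2-4q_l)}{t_2q_j-t_jq_2}+\mathcal O(\varepsilon^3).$$

*Step 4: integration across the shock.* On the unperturbed curve, $y_2-y_1=2(1-m)$, $y_3-y_2=2m$ and $t_2=2m\theta$. Along the middle eigenvector, $\dot r_1=x_3$, $\dot r_3=x_1$ and $\dot m=1+\mathcal O(\varepsilon)$. Substitution gives, up to $\mathcal O(\varepsilon^3)$,

$$\frac{\mathrm dr_1}{\mathrm dm}=\frac{2\gamma}5(1-m)\Big[1+3m-\frac{12\,m\,\theta}{(2-m)\theta-(1-m)}\Big],$$

$$\frac{\mathrm dr_3}{\mathrm dm}=\frac{2\gamma}5\,m\Big[4-3m-\frac{12(1-m)\,\theta}{(1+m)\theta+(1-m)}\Big].$$

The remainders are uniform on $[0,1]$, because the $\varepsilon$-derivatives of $\mathbf Z$ in (19) are continuous there.

Return to the original scale. Let $\rho_-$ be the value of $(v_1+v_2)/2$ at the harmonic end, and $\rho_+$ that of $(v_2+v_3)/2$ at the soliton end. At the opposite ends these quantities equal $v_+$ and $v_-$ respectively. Integrating in $m$, we obtain

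$$\rho_-=v_+-\frac{1-I_-}{50}\,\frac{V'''}{V'}\Delta^3+\mathcal O(\Delta^4),\qquad\rho_+=v_-+\frac{1-I_+}{50}\,\frac{V'''}{V'}\Delta^3+\mathcal O(\Delta^4).\tag{23}$$

*Step 5: the speeds.* At an edge with double zero $v_e$ and simple zero $2\rho-v_e$, Taylor's formula gives

$$c=-2f[v_e,v_e,2\rho-v_e]=\tfrac13V(v_e)+\tfrac23V(\rho)+\tfrac1{45}V'''\,(\rho-v_e)^3+\mathcal O(\Delta^4).\tag{24}$$

At the soliton end $s_+=c$. At the harmonic end $s_-=c+\mathfrak b/\sigma_0=3c-2V(v_-)$. Inserting (23) proves the expansions.

Since $G$ is increasing for KdV, $0<\theta\le\frac12$. The denominator in $I_-$ is positive, as this is the inequality $\sigma_2<\sigma_3$. From $\theta\le\frac12$ we deduce that the integrand of $I_-$ is at least $12(1-m)$, and that the integrand of $I_+$ is at most $6m(1-m)$. So $I_-\ge6$ and $0<I_+\le1$, which gives the bounds on $C_\pm$.

Exactness of either fitted speed thus forces $V'''\equiv0$. Conversely, if $V'''\equiv0$ then $\Gamma$ is affine. Step 2 gives $\rho_\pm=v_\mp$, and (24) has no remainder. □

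**Remark 4.** The idea of [CEGHS25] is to replace the conjugate wavenumber by the exact invariant of the soliton-limit system. This does not restore exactness. For (2), write $\mathcal M=\mathcal N(\xi,v)$ with $\xi=c-V(v)$. By (5), the modified rule solves

$$\frac{\mathrm d}{\mathrm dv}\big(\xi\,\partial_\xi\mathcal N-\mathcal N\big)=-V'\,\partial_\xi\mathcal N,\qquad\xi(v_-)=0 .$$

Expanding the action of the solitary wave gives

$$\mathcal N=\frac{24\,\xi^{5/2}}{5V'^2}\Big[1-\frac{9V''}{7V'^2}\,\xi+\Big(\frac{15V''^2}{7V'^4}-\frac{24V'''}{35V'^3}\Big)\xi^2+\mathcal O(\xi^3)\Big].$$

Matching powers of $v_--v$ leads to the prediction $s_+^{\rm fit}+\frac8{225}V'''\Delta^3+\mathcal O(\Delta^4)$. This exceeds the true speed by $\frac{I_+}{75}V'''\Delta^3+\mathcal O(\Delta^4)$.

**Remark 5.** The errors appear two orders beyond the KdV approximation. This is also where normal form theory meets its first obstacle to integrability [KM97].

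## 6.2 The jump condition

Consider the Euler–Korteweg system in mass Lagrangian coordinates, that is, $N=2$, $\tau\equiv1$, $b=1$:

$$\partial_tv=\partial_xu,\qquad\partial_tu=\partial_x\,\delta e[v].$$

Assume $f''>0$ and $f'''\ne0$. The Gurevich–Meshcherkin condition states that $\mathcal R=u+\int^v\sqrt{f''}$ takes the same value on both sides of a right-going dispersive shock. Let $I_0>0$ be the value of $\int_{s_-}^{s_+}\langle v_x^2\rangle\,\mathrm ds$ for the shock of (2) with $V(v)=v$, $v_-=1$ and $v_+=0$.

**Theorem 7.** *Across a weak right-going dispersive shock with $\Delta=|v_+-v_-|$,*

$$\mathcal R(\mathbf U_+)-\mathcal R(\mathbf U_-)=I_0\,\frac{(f''')^2}{16\,(f'')^{3/2}}\Big(\frac{f''''}{f'''}-\frac{\kappa'}\kappa\Big)\Delta^4+\mathcal O(\Delta^5),$$

*with coefficients evaluated at $v_-$. Thus the jump condition can hold for all weak shocks only if $f'''/\kappa$ is constant.*

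*Proof.* Translate so that $\mathbf U_-=0$, and normalize $f(0)=f'(0)=0$. Put $a=\sqrt{f''(0)}$, and evaluate all coefficients at $0$. By the proof of Theorem 5, throughout the shock $\mathbf U$, $c-a$ and $s-a$ are $\mathcal O(\Delta)$, and $v_x^2=\mathcal O(\Delta^3)$.

Let $\eta$ be a linear combination of $v,u,\mathcal Q,\mathcal H$. Let $\phi_\eta$ be its flux minus $a\eta$, normalized to vanish at $\mathbf U=0$. Along the shock,

$$\mathrm d\langle\phi_\eta\rangle=(s-a)\,\mathrm d\langle\eta\rangle .\tag{25}$$

Integrating by parts, we see that $\langle\eta\rangle=\mathcal O(\Delta^j)$ implies $\langle\phi_\eta\rangle=\mathcal O(\Delta^{j+1})$.

Take first $z=u+av$, for which $\phi_z=-2az-(\delta e-a^2v)$. Two applications of this principle give $\langle z\rangle=\mathcal O(\Delta^2)$ and $\langle\phi_z\rangle=\mathcal O(\Delta^3)$. On each profile, $u+cv$ and $\delta e-c^2v$ are constant. Hence $\phi_z-\langle\phi_z\rangle=-(c-a)^2(v-\langle v\rangle)$, and $\phi_z=\mathcal O(\Delta^3)$ pointwise.

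Write $\equiv$ for equality up to $\mathcal O(\Delta^4)$, and set $\mathsf A=f'''\langle v^3\rangle$ and $\mathsf C=\kappa\langle v_x^2\rangle$. From $\langle v\phi_z\rangle\equiv0$ we get $\langle vz\rangle\equiv-(\mathsf A+2\mathsf C)/(4a)$. The flux of $\mathcal Q=uv$ is $-(\frac12u^2+v\,\delta e+\frac12\kappa v_x^2-f)$. Therefore

$$\langle\mathcal Q\rangle\equiv-a\langle v^2\rangle-\frac{\mathsf A+2\mathsf C}{4a},\qquad\langle\phi_{\mathcal Q}\rangle\equiv-\frac{\mathsf A}3-\frac{3\mathsf C}2,\qquad\langle\mathcal H+a\mathcal Q\rangle\equiv\frac{\mathsf A+3\mathsf C}6,$$

$$\langle\phi_z\rangle\equiv-2a\langle z\rangle-\frac{f'''}2\langle v^2\rangle-\frac{f''''}{6f'''}\mathsf A-\frac{\kappa'}{2\kappa}\mathsf C .$$

It follows that $\eta_1=z-\frac{f'''}{4a^2}\mathcal Q$ has mean $\mathcal O(\Delta^3)$, so that $\langle\phi_{\eta_1}\rangle\equiv0$. Solving this relation for $\langle z\rangle$ gives

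$$\langle\eta_1\rangle\equiv-\frac{f''''}{12af'''}\mathsf A-\frac{\kappa'}{4a\kappa}\mathsf C+\frac{5f'''}{48a^3}(\mathsf A+3\mathsf C).$$

Add a constant multiple of $\mathcal H+a\mathcal Q$ to eliminate $\mathsf A$. We obtain a conserved density $\eta$ with

$$\langle\eta\rangle\equiv\frac\Lambda{4a}\,\mathsf C,\qquad\Lambda=\frac{f''''}{f'''}-\frac{\kappa'}\kappa .$$

At both edges, averages reduce to values at the edge state, and $\mathsf C=0$. Integrating (25) by parts thus gives

$$\phi_\eta(\mathbf U_+)=-\frac\Lambda{4a}\int_{s_-}^{s_+}\mathsf C\,\mathrm ds+\mathcal O(\Delta^5).$$

The same computation applies along the dispersionless curve $\mathcal R=\mathcal R(0)$, with $s=\sqrt{f''(v)}$ and $\mathsf C=0$. It gives $\phi_\eta=\mathcal O(\Delta^5)$ at the point of that curve where $v=v_+$. Since $\partial_u\phi_\eta=-2a+\mathcal O(\Delta)$, we conclude that

$$\mathcal R(\mathbf U_+)-\mathcal R(\mathbf U_-)=\frac\Lambda{8a^2}\int_{s_-}^{s_+}\mathsf C\,\mathrm ds+\mathcal O(\Delta^5).$$

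Finally, the rescaled shock converges to the KdV shock, with $\kappa v_x^2=2F$, $|\Gamma_\circ|=|f'''|/6$ and $|\nu|=|f'''|/(2a)$. Hence

$$\Delta^{-4}\int_{s_-}^{s_+}\mathsf C\,\mathrm ds\longrightarrow\frac{(f''')^2}{2a}\,I_0 .$$

The remainder is $\mathcal O(\Delta^5)$ because the jump of $\mathcal R$ is a smooth function of $\Delta$. □

**Remark 6.** Theorem 7 carries over to Eulerian coordinates, where the density $\rho$ plays the role of $v$, with $\tau=\rho$ and $b=-1$. Set $v=1/\rho$, $f_L=f_E/\rho$, $\kappa_L=\rho^5\kappa_E$ and

$$(\mu,c,\lambda_1,\lambda_2)_L=(\lambda_1,\lambda_2,\mu,-c)_E .$$

Then $F_L=F_E/\rho$, while $u$, $\Theta$ and $\mathbb S$ are unchanged. Integral curves and edge states therefore correspond. The necessary condition becomes that $(\rho^3f_E'')'/(\rho^3\kappa_E)$ be constant. For defocusing Schrödinger equations with $f_E'=\rho^p$, $p>0$, and $\kappa_E\propto1/\rho$, the jump condition thus fails whenever the nonlinearity is not cubic.

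# Appendix A. A priori bounds for large shocks

We prove Lemma 5. Let $t$ be any affine coordinate on the $v$-axis. Write the middle eigenvector as $P=p_0+p_1t+p_2t^2$, with $p_0,p_2>0$ and $p_1^2<4p_0p_2$. The polynomial $p_0-p_2t^2$ is $\mathbb S$-orthogonal to $P$. So (6) and (12) give, with $\psi=G^{-3/2}$,

$$\int_{v_2}^{v_3}\big[(p_0^2+p_0p_1t-p_1p_2t^3-p_2^2t^4)\,\psi\big]''\,\omega^{1/2}\,\mathrm dv=0 .\tag{26}$$

With $G_i=G(v_i)$, we also have $\dot v_2=-P(v_2)/(dG_2)$ and $\dot v_3=P(v_3)/(dG_3)$.

## A.1 The bound on the wave speed

Choose $t$ so that $[v_2,v_3]$ becomes $[-1,1]$. By (16), $G=|c|/2+\mathcal O(1)$, and $\psi$ is a constant times $1+\mathcal O(d/|c|)$ in $\mathcal C^2([-1,1])$. For constant $\psi$, only the term $p_2^2t^4$ contributes to (26). Hence

$$p_2^2\lesssim(p_0+p_2)^2\,d/|c| .$$

Since $\dot c=8p_2/d^2$ and $\dot d\gtrsim(p_0+p_2)/(d|c|)$, the first bound follows.

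## A.2 The bound on the crest

Choose $t=v-v_2$, and put $x=\sqrt{p_2/p_0}$ and $J_j=\int_0^d(t^j\psi)''\omega^{1/2}\,\mathrm dt$. Then (26) implies

$$J_4x^4\le2|J_3|x^3+2|J_1|x+J_0 .\tag{27}$$

Since $G$ is positive, increasing and concave, $\psi$ is convex and decreasing. Moreover

$$tG'\le G,\qquad G\ge\max(G_2,\,G_3t/d),\qquad G-G_2\le t\,G'(v_2).$$

The first inequality and (15) give $(t^4\psi)''\ge3t^2\psi$. Hence $J_4\gtrsim d^4G_3^{-3/2}$.

For the other integrals, use $\omega\le td$ and integrate by parts. The boundary terms at $t=d$ have a favorable sign, and we find

$$|J_j|\lesssim\sqrt d\int_0^dt^{j-3/2}\psi\,\mathrm dt\quad(j=1,3),\qquad0\le J_0\lesssim\sqrt d\int_0^dt^{-1/2}|\psi'|\,\mathrm dt .$$

The other two inequalities on $G$ then yield

$$|J_3|\lesssim d^3G_3^{-3/2},\qquad|J_1|\lesssim d\,G_2^{-1}G_3^{-1/2},\qquad J_0\lesssim\sqrt{d\,G'(v_2)}\;G_2^{-2},$$

where the last bound is obtained by taking $G$ as the variable of integration. By (27),

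$$d\,x\lesssim1+\Big(\frac{G_3}{G_2}\Big)^{1/3}+\Big(\frac{G_3}{G_2}\Big)^{1/2}\Big(\frac{d\,G'(v_2)}{G_3}\Big)^{1/8}.$$

Since $P(v_3)\le(1+d\,x)^2P(v_2)$, it follows that

$$\Big|\frac{\dot v_3}{\dot v_2}\Big|=\frac{P(v_3)\,G_2}{P(v_2)\,G_3}\lesssim1+\Big(\frac{d\,G'(v_2)}{G_3}\Big)^{1/4}.$$

Finally, $G'(v_2)\le V'(v_2)/6\lesssim1$ and, for $d\geq1$,

$$G_3\ge G_3-G_2=d\int_0^1\xi(1-\xi)\,V'(v_2+\xi d)\,\mathrm d\xi\ \ge\ \frac{V'(v_2+1)}{6d}.$$

Thus $|\dot v_3/\dot v_2|\lesssim\sqrt d$. □
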